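\documentclass[11pt,oneside]{amsart}

\title{Isogenies of K3 surfaces and cubic fourfolds via rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[marginratio={1:1, 1:1}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage{mathtools, amsthm, amsfonts, amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\Stau}{S^{\tau}}
\newcommand{\rto}{\dashrightarrow}
\newcommand{\lto}{\dashleftarrow}

\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\prim}{prim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\hilb}{Hilb}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\ns}{NS}
\DeclareMathOperator{\kthree}{K3}
\DeclareMathOperator{\og}{OG}
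\DeclareMathOperator{\cub}{cub}
\newcommand{\cublat}{\Lambda_{\cub}^0}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\begin{abstract}
An isogeny between projective K3 surfaces is rarely induced by a rational map.
We prove that it is always induced by a chain of dominant rational maps joining their
Hilbert schemes of points. This follows from a Torelli theorem for isogenies:
two projective hyperk\"ahler manifolds of the same known type with an isotropic divisor class
are isogenous if and only if they are connected by finitely many twists of Lagrangian fibrations.
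For an isogeny of non-special cubic fourfolds, we determine the exact number of steps needed to
connect their intermediate Jacobian fibrations; it is at most eleven.
For Fourier--Mukai partners of Picard number one, we give a single explicit step.
\end{abstract}

\maketitle

An \emph{isogeny} between complex projective K3 surfaces $S$ and $S'$ is a Hodge isometry
$T(S)_{\Q}\cong T(S')_{\Q}$ of their rational transcendental lattices.
The problem of explaining isogenies geometrically goes back to Shafarevich \cite{Sha}.
On the level of cycles it is solved: extending work of Mukai \cite{Muk},
Buskin and Huybrechts showed that every isogeny is algebraic \cite{Bus,HuyMot}.
Their cycles are built from Chern classes of twisted sheaves.

The analogy with abelian varieties suggests a stronger question: do isogenies come from dominant
rational maps? This has been studied by Inose, Nikulin and Ma \cite{Ino,NikMaps,Ma},
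with positive results for large Picard number.
For general K3 surfaces there are no such maps, see \cite{Chen,KK}.
It is also not enough to pass to birational maps between Hilbert schemes.
For instance, Brakkee \cite{Bra} proved that the two K3 surfaces $S$ and $\Stau$ associated to the
same cubic fourfold are Fourier--Mukai partners, hence isogenous.
But in Picard number one, $\hilb^n(S)$ and $\hilb^n(\Stau)$ are birational only when a Pell type
equation is solvable \cite{Bra,MMY}.

\medskip
We show that dominant rational maps do account for all isogenies, in every Picard number,
once the surfaces are replaced by their Hilbert schemes.

\begin{maintheorem}[see Cor.~\ref{K3Chain}, Prop.~\ref{SmoothChain}]\label{MainK3}
Let $\varphi\colon T(S)_{\Q}\to T(S')_{\Q}$ be an isogeny of projective K3 surfaces, and let
$n\geq 2$ be such that $S$ has a line bundle of degree $2n-2$.
Then $\varphi$ is induced by a chain of dominant rational maps between smooth projective $2n$-folds
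\[\hilb^n(S)=X_0\rto Y_1\lto X_1\rto\cdots\rto Y_k\lto X_k=\hilb^n(S'),\]
where $k\leq 46$, the $X_i$ are hyperk\"ahler of $\kthree^{[n]}$ type and $h^{2,0}(Y_i)=1$.

If $S$ and $S'$ have Picard number one and degree $2n-2$, then a non-zero multiple of $\varphi$ is
induced by such a chain in which the $Y_i$ are also of $\kthree^{[n]}$ type.
\end{maintheorem}

In Picard number one there is a converse, see Proposition~\ref{Converse}.

\medskip
The maps arise from Lagrangian fibrations. We call two hyperk\"ahler manifolds \emph{twists} of each
other if they have rational Lagrangian fibrations whose generic fibres are torsors under the same
abelian variety. Both then dominate the total space of this abelian variety.
Our main result says that twists generate all isogenies, wherever Lagrangian fibrations exist.

\begin{maintheorem}[see Thm.~\ref{TwistTorelli}]\label{MainHK}
Let $X$ and $X'$ be deformation equivalent projective hyperk\"ahler manifolds of $\kthree^{[n]}$,
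generalized Kummer, $\og6$ or $\og10$ type. Suppose that $X$ has a non-zero isotropic divisor class,
as is always the case when $\rho(X)\geq 5$.
For a linear map $\varphi\colon T(X)_{\Q}\to T(X')_{\Q}$, the following are equivalent:
\begin{enumerate}[label=\emph{(\roman*)}]
 \item $\varphi$ is a Hodge isometry;
 \item $\varphi$ is induced by a finite chain of twists within the deformation type of $X$.
\end{enumerate}
\end{maintheorem}

This also applies to cubic fourfolds that have no associated K3 surface.
For a non-special cubic fourfold $W$, let $J(W)$ be the hyperk\"ahler compactification of the
intermediate Jacobian fibration of its hyperplane sections \cite{LSV,Sac}.
Here we obtain a sharp statement.

\begin{maintheorem}[see Thm.~\ref{CubicChain}]\label{MainCubic}
Let $\varphi\colon\HH^4(W,\Q)_{\prim}\to\HH^4(W',\Q)_{\prim}$ be a Hodge isometry between
non-special cubic fourfolds. Let $\ell$ be the minimal number of generators of
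\[\HH^4(W,\Z)_{\prim}\big/\bigl(\HH^4(W,\Z)_{\prim}\cap\varphi^{-1}\HH^4(W',\Z)_{\prim}\bigr).\]
Then there are cubic fourfolds $W=W_0,\dots,W_{\ell}=W'$ such that $J(W_{i-1})$ and $J(W_i)$ have a
common twist of $\og10$ type, and these twists induce $\varphi$.
No shorter chain of this kind induces $\varphi$.
One always has $\ell\leq 11$, and this bound is attained.
\end{maintheorem}

Finally, for Fourier--Mukai partners $S$ and $S'$ of Picard number one and degree $d$, we show that
$\hilb^{2d+1}(S)$ and $\hilb^{2d+1}(S')$ always dominate a common hyperk\"ahler manifold of the same
dimension (Theorem~\ref{Partners}).
For the pair $S,\Stau$, the first of the two maps is multiplication by $3$ on a relative Picard variety.

\medskip
Twists of Lagrangian fibrations were studied by Markman \cite{MarLag}, Verbitsky \cite{VerDeg},
Abasheva--Rogov \cite{AR} and Huybrechts--Mattei \cite{HM}, and for $J(W)$ by
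Dutta--Mattei--Shinder \cite{DMS}.
Pairs of transverse Lagrangian fibrations are used in \cite{KLV} to study the Kobayashi pseudometric,
and in \cite{HS} to construct derived equivalences.
Factoring an isogeny into cyclic ones is the first step in \cite{Bus,HuyMot}, and in Markman's proof
that rational Hodge isometries in $\kthree^{[n]}$ type are algebraic \cite{MarIso}.
Our contribution is to realize every such factor by twisting along different fibrations in turn.
The method produces chains rather than single maps. It does not apply to hyperk\"ahler manifolds
without isotropic divisor classes, nor to Hodge similarities whose multiplier is not a square.

\section{Lattices}
This section contains the two factorization results for isometries that we need.
We write $(x,y)$ for the bilinear form and $(x)^2=(x,x)$.
The hyperbolic plane $U$ has a basis $e,f$ with $(e)^2=(f)^2=0$ and $(e,f)=1$.

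\medskip
Let $V$ be a non-degenerate quadratic space over $\Q$ and let $T\subset V$ be a non-degenerate subspace.

\begin{definition}
Let $f\in T^{\perp}$ be a non-zero isotropic vector. A \emph{shear of $T$ along $f$} is a map
\[\theta\colon T\to V,\qquad x\mapsto x+\lambda(x)f,\]
where $\lambda\colon T\to\Q$ is linear.
\end{definition}

A shear is an isometry onto its image, and this image is again orthogonal to $f$.
The inverse of a shear along $f$ is a shear along $f$, and so is the composition of two of them.
Shears are restrictions of Eichler transvections, and the next lemma is a form of a classical
identity between those, cf.\ \cite[Sec.~3]{GHS}.

\begin{lemma}\label{Reflection}
Write $V=U_{\Q}\oplus V_0$. Let $a\in V_0$ with $(a)^2=2r\neq 0$, and put $u=re+a-f$.
Then the reflection $s_a$ of $V_0$ is the composition of three shears
\[V_0=\langle e,f\rangle^{\perp}\longrightarrow\langle f,u\rangle^{\perp}
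\longrightarrow\langle u,e\rangle^{\perp}\longrightarrow\langle e,f\rangle^{\perp}=V_0\]
along $f$, $u$ and $e$, respectively.
\end{lemma}
\begin{proof}
We have $(u)^2=0$, $(u,f)=r$ and $(u,e)=-1$. For $x\in V_0$ put $c=(a,x)$.
Then $x_1=x-\tfrac{c}{r}f$ is orthogonal to $f$ and $u$, and
\[x_2=x_1-\tfrac{c}{r}u=s_a(x)-ce\]
is orthogonal to $u$ and $e$. The three shears are $x\mapsto x_1\mapsto x_2\mapsto x_2+ce$.
\end{proof}

\begin{proposition}\label{Shears}
Suppose that $b=\dim V\geq 3$ and that $T^{\perp}$ contains a non-zero isotropic vector.
Then every isometric embedding $\varphi\colon T\to V$ is a composition of at most $2b$ shears.
\end{proposition}
\begin{proof}
Put $T'=\varphi(T)$. By Witt's theorem $T'^{\perp}\cong T^{\perp}$, so there are non-zero isotropic
vectors $f\in T^{\perp}$ and $f'\in T'^{\perp}$.
The rational points of the quadric in $\P(V)$ are Zariski dense.
Hence there is an isotropic $e\in V$ with $(e,f)=1$ and $(e,f')\neq 0$.
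Let $V_0=\langle e,f\rangle^{\perp}$.

The shear $\alpha(x)=x-(x,e)f$ maps $T$ into $V_0$.
The shear $x\mapsto x-\frac{(x,e)}{(f',e)}f'$ maps $T'$ into $e^{\perp}$, and following it by the
shear $y\mapsto y-(y,f)e$ gives a map $\beta\colon T'\to V_0$.
Now $\beta\circ\varphi\circ\alpha^{-1}$ is an isometry between subspaces of $V_0$.
By the theorems of Witt and Cartan--Dieudonn\'e, it is the restriction of a product of
$j\leq b-2$ reflections of $V_0$.

We apply Lemma~\ref{Reflection} to each of these, interchanging $e$ and $f$ for every second one.
The last shear of one reflection and the first shear of the next are then along the same vector,
so $2j+1$ shears suffice. Adding the three shears in $\alpha$ and $\beta^{-1}$ gives at most $2b$.
\end{proof}

For Theorem~\ref{MainCubic} we need an integral version, based on Kneser's neighbours \cite{Kne}.
Let $M$ be an even lattice. A \emph{neighbour} of $M$ is a lattice of the form
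\[M_{a,r}=\{x\in M\mid (a,x)\in r\Z\}+\Z\,\tfrac{a}{r}\subset M_{\Q},\]
where $a\in M$ and $r\geq 1$ satisfy $(a)^2\in 2r^2\Z$ and $(a,M)+r\Z=\Z$.

\begin{lemma}\label{NeighbourShears}
Let $\Lambda=U\oplus M$ and let $M'=M_{a,r}$ be a neighbour of $M$.
There are a sublattice $U'\cong U$ of $\Lambda$ and a composition of two shears
$\theta\colon M_{\Q}\to\Lambda_{\Q}$ such that $\theta(M')=U'^{\perp}\subset\Lambda$.
\end{lemma}
\begin{proof}
The vector $u=re+a-\frac{(a)^2}{2r}f\in\Lambda$ is isotropic and $(u,\Lambda)=\Z$.
As $\Lambda$ is even, $u$ lies in a sublattice $U'\cong U$, and $u^{\perp}=\Z u\oplus U'^{\perp}$.
The shear $x\mapsto x-\frac{(a,x)}{r}f$ maps $M_{\Q}$ onto $\langle f,u\rangle^{\perp}_{\Q}$.
Let $\theta$ be its composition with the projection to $U'^{\perp}_{\Q}$, which is a shear along $u$.

Take $y=\alpha e+\beta f+z\in u^{\perp}$, with $z\in M$.
Then $y-\frac{\alpha}{r}u$ is orthogonal to $f$ and $u$, so the projection of $y$ to $U'^{\perp}$
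is $\theta(z-\frac{\alpha}{r}a)$. The condition $(y,u)=0$ reads
\[(a,z)+\beta r-\alpha\tfrac{(a)^2}{2r}=0.\]
For given $\alpha$ and $z$, it has a solution $\beta\in\Z$ if and only if $r\mid(a,z)$.
Thus $\theta^{-1}(U'^{\perp})=M'$.
\end{proof}

For lattices $M,M'$ spanning the same space, let $\ell(M,M')$ be the minimal number of generators of
$M/(M\cap M')$. We have
\begin{equation}\label{Triangle}
\ell(M,M'')\leq\ell(M,M')+\ell(M',M''),
\end{equation}
because $M/(M\cap M'\cap M'')$ is an extension of $M/(M\cap M')$ by a subgroup of $M'/(M'\cap M'')$.
An even lattice is \emph{maximal} if it has no proper even overlattice of finite index.

\begin{lemma}\label{NeighbourChain}
Let $M$ and $M'$ be maximal even lattices spanning the same quadratic space, and put $\ell=\ell(M,M')$.
Then $2\ell\leq\rk M$, and there are maximal even lattices $M=M_0,\dots,M_{\ell}=M'$ such that
$M_i$ is a neighbour of $M_{i-1}$.
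\end{lemma}
\begin{proof}
We first work over $\Z_p$, for a prime $p$ with $M_p\neq M'_p$.
Write $(M_p,M'_p)=p^{-k}\Z_p$. Maximality implies $k>0$, as well as $p^kM'_p\subset M_p$ and
$p^kM_p\subset M'_p$. Choose $v\in M_p$ and $w\in M'_p$ with $(v,w)=p^{-k}$, and put $a_p=p^kw$.
The lattices
\[H=\langle a_p,v\rangle\subset M_p\qquad\text{and}\qquad H'=\langle w,p^kv\rangle\subset M'_p\]
are unimodular and span the same plane. So $M_p=H\oplus K$ and $M'_p=H'\oplus K'$, where $K$ and $K'$
are maximal even lattices in the complement of this plane. It follows that
\[M_p/(M_p\cap M'_p)\cong\Z/p^k\Z\oplus K/(K\cap K').\]
By induction on the rank, $2\ell(M_p,M'_p)\leq\rk M$.
Moreover, $(a_p)^2\in 2p^{2k}\Z_p$ and $(a_p,v)=1$, so
\[H'\oplus K=\{x\in M_p\mid (a_p,x)\in p^k\Z_p\}+\Z_p\,p^{-k}a_p.\]
This lattice is maximal, and $\ell(H'\oplus K,M'_p)=\ell(M_p,M'_p)-1$.

Now let $r$ be the product of the numbers $p^k$ over all such primes, and choose $a\in M$ with
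$a\equiv a_p$ modulo $p^{2k}M_p$ for each of them.
Then $M_1=M_{a,r}$ is a neighbour of $M$. Its completion is $H'\oplus K$ if $p\mid r$, and $M_p$ otherwise.
Since $\ell(M,M')=\max_p\ell(M_p,M'_p)$, we get $\ell(M_1,M')=\ell-1$ when $\ell>0$, and conclude by induction.
\end{proof}

\section{Twists of Lagrangian fibrations}
We recall the results on hyperk\"ahler manifolds that we use, and then compute the effect of a twist
on transcendental cohomology.

\subsection{Torelli and existence of fibrations}
For a smooth projective variety $Y$, let $T(Y)$ be the smallest primitive sub-Hodge structure of
$\HH^2(Y,\Z)/\text{torsion}$ whose complexification contains $\HH^{2,0}(Y)$.
It is a birational invariant, and dominant rational maps induce injective pull-backs on it.
The Hodge structure $T(Y)_{\Q}$ meets $\ns(Y)_{\Q}$ trivially, and it is irreducible if $h^{2,0}(Y)=1$.

By a hyperk\"ahler manifold we mean a compact K\"ahler irreducible holomorphic symplectic manifold
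of dimension $2n\geq 4$. Its second cohomology carries the Beauville--Bogomolov--Fujiki form.
We say that it is of \emph{known type} if it is of one of the types in Theorem~\ref{MainHK}.

\begin{theorem}[\cite{VerTor}, {\cite[Thm.~1.6]{MarSur}}]\label{Torelli}
Let $X$ and $X'$ be projective hyperk\"ahler manifolds, and let $p\colon\HH^2(X,\Z)\to\HH^2(X',\Z)$ be a
parallel transport operator which is a Hodge isometry.
Then $p|_{T(X)}$ is induced by a birational map $X\rto X'$.
\end{theorem}

Indeed, $p$ differs from the action of a birational map by reflections in prime exceptional divisors,
and these act trivially on $T(X')$.

\begin{theorem}[\cite{MarLag,Mat,MR,MO}]\label{SYZ}
Let $X$ be a projective hyperk\"ahler manifold of known type and let $f\in\ns(X)_{\Q}$ be non-zero and
isotropic. There are a projective hyperk\"ahler manifold $\widetilde{X}$ with a Lagrangian fibration
$\pi\colon\widetilde{X}\to\P^n$ and a parallel transport Hodge isometry
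$p\colon\HH^2(X,\Z)\to\HH^2(\widetilde{X},\Z)$ such that $p(f)$ is proportional to $c_1(\pi^*\mO(1))$.
\end{theorem}

The cited papers prove this for $f$ in the closure of the birational K\"ahler cone, with $p$ induced by
a birational map. To reduce to this case, rescale $f$ so that it is integral and has positive degree
with respect to an ample class. If $(f,E)<0$ for a prime exceptional divisor $E$, then the reflection
in $E$ lowers this degree and keeps it positive. Such reflections are monodromy operators, and after
finitely many of them $f$ lies in the closure of the birational K\"ahler cone, see \cite[Sec.~5, 6]{MarSur}.

\subsection{Degenerate twistor deformations}
Let $\pi\colon X\to\P^n$ be a Lagrangian fibration of a hyperk\"ahler manifold with symplectic form
$\sigma$, and let $\eta$ be the Fubini--Study form.

\begin{theorem}[\cite{VerDeg,SV}]\label{Twistor}
There is a smooth family of hyperk\"ahler manifolds $X_t$, $t\in\C$, with the same underlying
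differentiable manifold as $X=X_0$, such that $\sigma+t\pi^*\eta$ is a holomorphic symplectic form on $X_t$.
The map $\pi\colon X_t\to\P^n$ is a holomorphic Lagrangian fibration for all $t$, and the complex
structure on its smooth fibres does not depend on $t$.
\end{theorem}

The family is constructed in \cite{VerDeg}. That all its members are K\"ahler is proved in \cite{SV}.

\subsection{The isometry induced by a twist}
\begin{definition}
Two projective hyperk\"ahler manifolds $X$ and $X'$ are \emph{twists} of each other if they have
birational hyperk\"ahler models with Lagrangian fibrations over $\P^n$, whose generic fibres are torsors
under the same abelian variety $A$ over $\C(\P^n)$.
\end{definition}

The birational maps, the fibrations and the actions of $A$ are part of the data.
In this subsection we replace $X$ and $X'$ by the models in question.
Let $Y$ be a smooth projective variety over $\P^n$ with generic fibre $A$.
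A zero-cycle $z$ of degree $m>0$ on the generic fibre of $X$ defines a dominant rational map
\[\mu\colon X\rto Y,\qquad x\mapsto mx-z\]
of degree $m^{2n}$. In the same way we get $\mu'\colon X'\rto Y$, with some $m'>0$.
Passing to multiples of the zero-cycles, we can arrange that $m=m'$.

\medskip
Fix a dense Zariski open $B\subset\P^n$ over which both fibrations are smooth, $Y$ is an abelian scheme
$\mA\to B$, and $\mu$ and $\mu'$ are finite \'etale morphisms.
The local systems of first rational cohomology of $X_B$, $X'_B$ and $\mA$ are identified.
We denote them by $\mathcal{H}$.
If $\alpha\in\HH^2(X_B,\Q)$ vanishes on the fibres, the Leray spectral sequence gives a class
$[\alpha]\in\HH^1(B,\mathcal{H})$, which is zero if and only if $\alpha\in\pi^*\HH^2(B,\Q)$.

\begin{lemma}\label{Leray}
The classes in $T(X)_{\Q}$ vanish on the smooth fibres, and the map
$T(X)_{\Q}\to\HH^1(B,\mathcal{H})$, $\alpha\mapsto[\alpha]$, is injective.
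\end{lemma}
\begin{proof}
The kernel of the restriction to a smooth fibre is a sub-Hodge structure containing $\sigma$,
so it contains $T(X)_{\Q}$.
Suppose that $[\alpha]=0$. Then $\alpha|_{X_B}$ is a class of weight two in the image of $\pi^*$.
Morphisms of mixed Hodge structures are strict, and $W_2\HH^2(B,\Q)$ is the image of
$\HH^2(\P^n,\Q)$ \cite{Del}. So $\alpha|_{X_B}$ is the restriction of a divisor class.
The kernel of $\HH^2(X,\Q)\to\HH^2(X_B,\Q)$ is also spanned by divisor classes.
Hence $\alpha\in T(X)_{\Q}\cap\ns(X)_{\Q}=0$.
\end{proof}

\begin{proposition}\label{Induced}
We have $h^{2,0}(Y)=1$, and $\mu$ and $\mu'$ induce isomorphisms on rational transcendental cohomology.
The isomorphism of Hodge structures
\[\psi=\tfrac{m}{m'}\,\mu'^*\circ(\mu^*)^{-1}\colon T(X)_{\Q}\to T(X')_{\Q}\]
is the unique map with $[\psi(\alpha)]=[\alpha]$ for all $\alpha$.
If $X$ and $X'$ are deformation equivalent, then $\psi$ is an isometry.
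\end{proposition}
\begin{proof}
On each fibre, $\mu\colon X_B\to\mA$ is multiplication by $m$ up to translation.
So $\mu^*$ is bijective on the rational cohomology of the fibres, and hence on that of the total spaces.
From $\mu_*\mu^*=m^{2n}$ we deduce $\mu^*\mu_*=m^{2n}$ on $\HH^2(X_B,\C)$.
The trace $\mu_*\sigma$ is a holomorphic two-form on $Y$, and $\HH^{2,0}(X)$ injects into $\HH^2(X_B,\C)$.
It follows that $\mu^*\mu_*\sigma=m^{2n}\sigma$. Thus $h^{2,0}(Y)=1$, and
$\mu^*\colon T(Y)_{\Q}\to T(X)_{\Q}$ is an isomorphism. The same holds for $\mu'$.

Let $\beta\in T(Y)_{\Q}$. It vanishes on the fibres of $\mA$, because $\mu^*\beta$ vanishes on those of $X_B$.
As $\mu^*$ acts on $\mathcal{H}$ by $m$, we have $[\mu^*\beta]=m[\beta]$, and likewise
$[\mu'^*\beta]=m'[\beta]$. So $[\psi(\alpha)]=[\alpha]$, and Lemma~\ref{Leray} gives uniqueness.
In particular, $\psi$ does not depend on the zero-cycles.

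For the last claim, take $m=m'$ and let $\sigma'=\psi(\sigma)$.
Then $\sigma$ and $\sigma'$ are pull-backs of the same form on $Y$ under maps of the same degree, so
$\int_X(\sigma\bar{\sigma})^n=\int_{X'}(\sigma'\bar{\sigma}')^n$.
The Fujiki constants of $X$ and $X'$ agree, which gives $(\sigma,\bar{\sigma})=(\sigma',\bar{\sigma}')$.
If $\psi^{\dagger}$ is the adjoint of $\psi$, then the Hodge endomorphism $\psi^{\dagger}\psi-\id$ kills
$\sigma$. It vanishes by irreducibility.
\end{proof}

We call $\psi$ the map \emph{induced} by the twist. A chain of twists induces the composition of these maps.

\section{Isogenies as chains of twists}
We can now state Theorem~\ref{MainHK} in its precise form.

\begin{theorem}\label{TwistTorelli}
Let $X$ and $X'$ be deformation equivalent projective hyperk\"ahler manifolds of known type, and suppose
that $\ns(X)$ contains a non-zero isotropic class.
A linear map $\varphi\colon T(X)_{\Q}\to T(X')_{\Q}$ is a Hodge isometry if and only if it is induced by a
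chain of twists $X=X_0,X_1,\dots,X_k=X'$, with all $X_i$ deformation equivalent to $X$.
One can take $k\leq 2b_2(X)$.
\end{theorem}

The idea of the proof is as follows. A degenerate twistor deformation moves the period $\sigma$ to
$\sigma+tf$, where $f$ is the class of the fibration. For suitable $t$, this is a shear of the rational
transcendental lattice. The class $f$ stays algebraic, but the rest of the N\'eron--Severi group changes.
The deformed manifold therefore has new isotropic classes, hence new Lagrangian fibrations, along which
we can deform again. By Proposition~\ref{Shears}, every isometry is reached in this way.

\begin{remark}
The assumption on $\ns(X)$ cannot be dropped, since it is necessary for $X$ to have any twist.
The deformation type enters only through Theorem~\ref{SYZ}.
So the theorem holds for every deformation type satisfying this form of the SYZ conjecture.
\end{remark}

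\subsection{Proof of Theorem~\ref{MainHK}}
We first realize a single shear.

\begin{proposition}\label{OneShear}
Let $X$ be a projective hyperk\"ahler manifold of known type and let
$\theta\colon T(X)_{\Q}\to\HH^2(X,\Q)$ be a shear along $f$.
There are a twist $X'$ of $X$, inducing $\psi\colon T(X)_{\Q}\to T(X')_{\Q}$, and a parallel transport
operator $p\colon\HH^2(X',\Z)\to\HH^2(X,\Z)$ such that $p\circ\psi=\theta$.
If $f$ is the class of a Lagrangian fibration of $X$, the twist can be taken with respect to this fibration.
\end{proposition}
\begin{proof}
The class $f$ lies in $T(X)_{\Q}^{\perp}=\ns(X)_{\Q}$.
By Theorems~\ref{SYZ} and \ref{Torelli} we can assume, after rescaling $f$, that there is a Lagrangian
fibration $\pi\colon X\to\P^n$ such that $f$ is the class of $\pi^*\eta$.
Write $\theta(x)=x+\lambda(x)f$ and put $t=\lambda_{\C}(\sigma)$.
Let $X'=X_t$ be as in Theorem~\ref{Twistor}, and let $p$ be given by the identity of the underlying
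differentiable manifold.

The period of $X'$ is $\sigma+tf=\theta_{\C}(\sigma)$.
The orthogonal complement of $\theta(T(X)_{\Q})$ consists of rational $(1,1)$-classes on $X'$.
It is isometric to $\ns(X)_{\Q}$, so it contains a class of positive square.
Hence $X'$ is projective \cite{HuyBasic}.
As $\theta$ is defined over $\Q$, we have $T(X')_{\Q}=\theta(T(X)_{\Q})$.

The fibrations $X\to\P^n$ and $X'\to\P^n$ are the same differentiable map.
In particular, they are smooth over the same open set $B$.
Over $B$, each is a torsor under its relative Albanese variety, which is an abelian scheme.
By Theorem~\ref{Twistor}, these two abelian schemes have the same integral variation of Hodge structure.
By \cite[4.4.3]{Del}, there is an algebraic isomorphism between them inducing the identity on $R^1\pi_*\Z$.
This makes $X'$ a twist of $X$.

Finally, $f$ is pulled back from the base, so $[\theta(\alpha)]=[\alpha]$ in $\HH^1(B,\mathcal{H})$ for all
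$\alpha\in T(X)_{\Q}$. Proposition~\ref{Induced} gives $p\circ\psi=\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TwistTorelli}]
A chain of twists within one deformation type induces a Hodge isometry by Proposition~\ref{Induced}.
Conversely, let $\varphi$ be a Hodge isometry.
Choose a parallel transport operator $p'\colon\HH^2(X',\Z)\to\HH^2(X,\Z)$.
By Proposition~\ref{Shears}, applied to $T(X)_{\Q}\subset\HH^2(X,\Q)$, we have
\[p'\circ\varphi=\theta_k\circ\cdots\circ\theta_1\]
for shears $\theta_i$, with $1\leq k\leq 2b_2(X)$.

We construct twists $X_i$ of $X_{i-1}$, inducing maps $\psi_i$, and parallel transport operators
$p_i\colon\HH^2(X_i,\Z)\to\HH^2(X,\Z)$ such that
\[p_i\circ\psi_i\circ\cdots\circ\psi_1=\theta_i\circ\cdots\circ\theta_1.\]
Start with $X_0=X$ and $p_0=\id$.
Given $X_{i-1}$, the map $p_{i-1}^{-1}\circ\theta_i\circ p_{i-1}$ is a shear of $T(X_{i-1})_{\Q}$.
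Proposition~\ref{OneShear} yields $X_i$, $\psi_i$ and an operator $p$, and we put $p_i=p_{i-1}\circ p$.

The parallel transport operator $q=p'^{-1}\circ p_k\colon\HH^2(X_k,\Z)\to\HH^2(X',\Z)$ now satisfies
$q\circ\psi_k\circ\cdots\circ\psi_1=\varphi$. So it preserves periods.
By Theorem~\ref{Torelli}, its restriction to $T(X_k)$ is induced by a birational map $X_k\rto X'$.
Using this map to replace $X_k$ by $X'$ in the last twist, we obtain the required chain.
\end{proof}

\section{K3 surfaces and cubic fourfolds}
In this section we deduce Theorems~\ref{MainK3} and \ref{MainCubic}, and then return to Fourier--Mukai partners.
For a K3 surface $S$, we write $\widetilde{\HH}(S,\Z)$ for its Mukai lattice and $M_S(v)$ for the moduli
space of stable sheaves with primitive Mukai vector $v$.

\subsection{Hilbert schemes of isogenous K3 surfaces}

\begin{corollary}\label{K3Chain}
Let $\varphi\colon T(S)_{\Q}\to T(S')_{\Q}$ be an isogeny, and let $L$ be a line bundle on $S$ of degree
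$2n-2>0$. Then $\varphi$ is induced by a chain of dominant rational maps
\[\hilb^n(S)=X_0\rto Y_1\lto X_1\rto\cdots\rto Y_k\lto X_k=\hilb^n(S')\]
with $k\leq 46$, where the $X_i$ are of $\kthree^{[n]}$ type and the $Y_i$ are smooth projective $2n$-folds
with $h^{2,0}=1$.
\end{corollary}
\begin{proof}
We have $T(\hilb^n(S))=T(S)$ and $\ns(\hilb^n(S))=\ns(S)\oplus\Z\delta$ with $(\delta)^2=2-2n$.
The class $L-\delta$ is isotropic, so Theorem~\ref{TwistTorelli} applies with $b_2=23$.
For each twist, take the two maps of Proposition~\ref{Induced} with $m=m'$.
\end{proof}

To identify the varieties $Y_i$, we use manifolds that have only one fibration.

\begin{lemma}\label{UniqueFib}
Let $X$ be of $\kthree^{[n]}$ or $\og10$ type with $\ns(X)\cong U$.
Then any two Lagrangian fibrations on birational hyperk\"ahler models of $X$ are birationally isomorphic.
\end{lemma}
\begin{proof}
Such a fibration is determined by an isotropic ray in the closure of the birational K\"ahler cone.
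Suppose that both isotropic rays of $U$ lie in this closure. Then $X$ has no prime exceptional divisor.
The reflection in the $(-2)$-class $e-f$ is a Hodge monodromy operator \cite{MarSur,Ono}.
By \cite[Thm.~1.6]{MarSur} it is induced by a birational automorphism, which exchanges the two fibrations.
\end{proof}

Let $(S,L)$ be a polarized K3 surface of degree $d=2g-2$ with $\pic(S)=\Z L$.
The compactified Jacobian $J(S)=M_S(0,L,1-g)$ of the linear system $|L|$ is of $\kthree^{[g]}$ type.
Its twists include $\hilb^g(S)$ and $P(S)=M_S(0,L,0)$, which are birational to the relative Picard
varieties of degree $g$ and $g-1$. We have $\HH^2(P(S),\Z)=U\oplus T(S)$ with $\ns(P(S))=U$.

\begin{proposition}\label{SmoothChain}
Let $S$ and $S'$ have Picard number one and degree $2g-2$, and let $\varphi$ be an isogeny between them.
There are K3 surfaces $S=S_0,\dots,S_k=S'$ of Picard number one and degree $2g-2$, with $k\leq 21$, and
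projective manifolds $Z_i$ of $\kthree^{[g]}$ type with dominant rational maps
\[\hilb^g(S)\rto J(S_0)\lto Z_1\rto J(S_1)\lto\cdots\rto J(S_k)\lto\hilb^g(S')\]
inducing a non-zero multiple of $\varphi$.
\end{proposition}
\begin{proof}
First, let $X$ be of $\kthree^{[g]}$ type with $\ns(X)\cong U$.
Markman's extension $\widetilde{\Lambda}\supset\HH^2(X,\Z)=v^{\perp}$ \cite[Sec.~9]{MarSur} splits as
$U\oplus H$. Here $H$ is even unimodular of signature $(3,19)$, with algebraic part $\Z v$.
By the surjectivity of the period map, $(H,v)\cong(\HH^2(S_X,\Z),L_X)$ for a polarized K3 surface of Picard
number one and degree $2g-2$. So $X$ is birational to $P(S_X)$ by \cite[Cor.~9.9]{MarSur}.
By Lemma~\ref{UniqueFib}, the variety $Y$ attached to any twist of $X$ is birational to $J(S_X)$.

The polarized K3 surfaces of degree $2g-2$ for which all curves in $|L|$ are integral form a connected family.
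This gives a parallel transport operator $p'\colon\HH^2(P(S'),\Z)\to\HH^2(P(S),\Z)$ mapping $U$ to $U$.
Then $p'\circ\varphi$ is an isometry of $T(S)_{\Q}$, hence a product of $k$ reflections $s_a$ with
$a\in T(S)$ and $1\leq k\leq 21$.
Decompose each of them as in Lemma~\ref{Reflection}, and run the proof of Theorem~\ref{TwistTorelli}
with these shears. We get a chain of twists $P(S)=X_0,\dots,X_{3k}=P(S')$ inducing $\varphi$.

In Lemma~\ref{Reflection}, the vector $u$ is now integral with $(u,e)=-1$.
So $\ns(X_j)\cong U$ whenever $j\not\equiv 1\bmod 3$.
Put $S_i=S_{X_{3i}}$, with $S_0=S$ and $S_k=S'$, and let $Z_i=X_{3i-2}$.
Then $Z_i$ dominates $J(S_{i-1})$ and $J(S_{X_{3i-1}})$.
The latter is birational to $J(S_i)$, because $X_{3i-1}$ and $X_{3i}$ are twists of each other.
Finally, we add the twist between $\hilb^g$ and $P$ at both ends.
These induce $\pm\id$, as a transcendental lattice of odd rank has no other rational Hodge isometries \cite{Zar}.
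\end{proof}

This completes the proof of Theorem~\ref{MainK3}.
The converse below holds for arbitrary dominant rational maps, not just for those coming from twists.

\begin{proposition}\label{Converse}
Let $S$ and $S'$ be K3 surfaces of Picard number one, both having a line bundle of degree $2n-2>0$.
Then $S$ and $S'$ are isogenous if and only if $\hilb^n(S)$ and $\hilb^n(S')$ are joined by a chain of
dominant rational maps between smooth projective $2n$-folds with $h^{2,0}=1$.
\end{proposition}
\begin{proof}
One direction is Corollary~\ref{K3Chain}.
Conversely, a chain induces an isomorphism of Hodge structures $\psi\colon T(S)_{\Q}\to T(S')_{\Q}$.
Each map multiplies $\int(\sigma\bar{\sigma})^n$ by its degree.
So $c=\psi^{\dagger}\psi$ acts on $\sigma$ by a positive real number whose $n$-th power is rational.
The Hodge endomorphisms of $T(S)_{\Q}$ form a totally real field of degree dividing $21$ \cite{Zar}.
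All conjugates of $c$ are therefore equal to $\pm c$, and as $\Q(c)$ has odd degree, $c\in\Q$.
The discriminants of $T(S)$ and $T(S')$ agree up to squares, so $c^{21}$ is a square.
Hence $c$ is a square, and $\psi/\sqrt{c}$ is an isogeny.
\end{proof}

\subsection{Cubic fourfolds}
Let $W$ be a smooth cubic fourfold which is not special in the sense of \cite{Has}.
Denote by $T(W)$ its primitive middle cohomology, with the sign of the form changed and viewed as a
Hodge structure of weight two. As a lattice, it is isomorphic to
\[\cublat=E_8(-1)^{\oplus 2}\oplus U^{\oplus 2}\oplus A_2(-1).\]
This lattice has discriminant group $\Z/3\Z$, so it is maximal.

The intermediate Jacobians of the smooth hyperplane sections of $W$ form an abelian scheme.
It extends to a Lagrangian fibration $J(W)\to\P^5$, with $J(W)$ of $\og10$ type \cite{LSV,Sac}.
There is a Hodge isometry
\[\HH^2(J(W),\Z)\cong U\oplus T(W),\]
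where $U=\ns(J(W))$, see \cite[Sec.~4]{MO} and \cite[Sec.~4]{DMS}.
We also use Onorati's theorem \cite{Ono}, by which every orientation preserving isometry between the
second cohomology lattices of two manifolds of $\og10$ type is a parallel transport operator.

\begin{lemma}\label{OGTen}
Let $X$ be of $\og10$ type with $\ns(X)\cong U$.
Then $T(X)$ is Hodge isometric to $T(W)$ for a non-special cubic fourfold $W$, and every such Hodge
isometry is induced by a birational map $X\rto J(W)$.
\end{lemma}
\begin{proof}
The lattice $T(X)=U^{\perp}$ has the same signature and discriminant form as $\cublat$, so it is
isomorphic to $\cublat$ \cite[Cor.~1.13.3]{NikLat}.
It contains no non-zero Hodge classes. Hence it is the primitive cohomology of a smooth non-special cubic
fourfold, by \cite{Laz,Loo}.
Extend a Hodge isometry $T(X)\cong T(W)$ to $\HH^2(X,\Z)$ by an isometry of the summands $U$.
After changing the sign on $U$ if necessary, it preserves orientations. Now apply Theorem~\ref{Torelli}.
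\end{proof}

By a \emph{chain of length $k$} from $W$ to $W'$ we mean non-special cubic fourfolds $W=W_0,\dots,W_k=W'$,
together with manifolds $Z_1,\dots,Z_k$ of $\og10$ type such that $Z_i$ is a twist of both $J(W_{i-1})$
and $J(W_i)$. By Lemma~\ref{UniqueFib}, it gives dominant rational maps
\[J(W_0)\lto Z_1\rto J(W_1)\lto\cdots\lto Z_k\rto J(W_k).\]
A chain of length zero is a birational map $J(W)\rto J(W')$. In that case $W\cong W'$ by \cite{Voi}.

\begin{theorem}\label{CubicChain}
Let $\varphi\colon T(W)_{\Q}\to T(W')_{\Q}$ be a Hodge isometry between non-special cubic fourfolds.
The minimal length of a chain inducing $\varphi$ is
\[\ell=\ell\bigl(T(W),\varphi^{-1}T(W')\bigr).\]
We have $\ell\leq 11$, and for every $W$ there are $W'$ and $\varphi$ with $\ell=11$.
\end{theorem}
\begin{proof}
Lemma~\ref{NeighbourChain} gives $\ell\leq 11$ and a sequence of neighbours
$T(W)=M_0,\dots,M_{\ell}=\varphi^{-1}T(W')$. Put $X_0=J(W)$.
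Suppose that $X_{i-1}$ has been constructed, with $\ns(X_{i-1})\cong U$, and that the twists so far identify
$T(X_{i-1})$ with $M_{i-1}$.
Apply Proposition~\ref{OneShear} to the two shears of Lemma~\ref{NeighbourShears}.
We get a twist $Z_i$ of $X_{i-1}$ and a twist $X_i$ of $Z_i$, such that $\ns(X_i)\cong U$ and $T(X_i)$ is
identified with $M_i$.
By Lemma~\ref{OGTen}, each $X_i$ is birational to some $J(W_i)$, and $\varphi\colon M_{\ell}\to T(W')$ is
induced by a birational map $X_{\ell}\rto J(W')$. This is a chain of length $\ell$ inducing $\varphi$.

For the lower bound, let $Z$ be a twist of $J(W)$ of $\og10$ type, inducing
$\psi\colon T(Z)_{\Q}\to T(W)_{\Q}$.
We claim that $\psi(T(Z))$ is a sublattice of $T(W)$ with cyclic quotient.
We can assume that the fibration on $Z$ is a morphism. Let $f$ be the primitive generator of its ray.
The discriminant form of $\HH^2(Z,\Z)$ has no non-zero isotropic element, so $f$ has divisibility one.
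Thus it lies in a sublattice $U\subset\HH^2(Z,\Z)$, and $f^{\perp}=\Z f\oplus U^{\perp}$.
The projection $\theta\colon T(Z)\to U^{\perp}$ is a shear along $f$.
Its cokernel is cyclic, since $f^{\perp}/T(Z)\cong\Z$.

By Proposition~\ref{OneShear}, $\theta$ is induced by a twist $X$ of $Z$ with respect to the same fibration,
with $T(X)=U^{\perp}$ and $\ns(X)=U$.
By Lemmas~\ref{UniqueFib} and \ref{OGTen}, the fibrations on $X$ and on $J(W)$ both have rational sections.
So their generic fibres are trivial torsors under the same abelian variety.
Taking $m=m'=1$ in Proposition~\ref{Induced}, we see that $\psi\circ\theta^{-1}$ is induced by a birational
map $X\rto J(W)$. It therefore maps $U^{\perp}$ onto $T(W)$, which proves the claim.

Given a chain of length $k$ inducing $\varphi$, view all lattices $T(W_i)$ inside $T(W)_{\Q}$.
By the claim, $T(Z_i)\subset T(W_{i-1})\cap T(W_i)$ and $\ell(T(W_{i-1}),T(W_i))\leq 1$.
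Now \eqref{Triangle} gives $\ell\leq k$.

Finally, let $p\equiv 1\bmod 3$ be a prime. Then $T(W)\otimes\Z_p$ is a sum of eleven hyperbolic planes
$\langle e_j,f_j\rangle$. Replace them by $\langle p^{-1}e_j,pf_j\rangle$, and leave the other completions
unchanged. The resulting lattice $M'\subset T(W)_{\Q}$ lies in the genus of $\cublat$.
As in Lemma~\ref{OGTen}, it is Hodge isometric to some $T(W')$, and $\ell(T(W),M')=11$.
\end{proof}

For very general $W$, the only Hodge isometries of $T(W)_{\Q}$ are $\pm\id$.
So there are isogenous cubic fourfolds that are not joined by any chain of length less than eleven.

\subsection{Fourier--Mukai partners}
Let $\pic(S)=\Z L$ with $(L)^2=d$. Every Fourier--Mukai partner of $S$ is of the form
$M_S(r,L,s)\cong M_S(s,L,r)$, where $d=2rs$ and $\gcd(r,s)=1$ \cite[Prop.~2.1]{MMY}.
So we can assume that $s$ is odd.

\medskip
The curves in $|2L|$ have genus $n=2d+1$, and a general $\xi\in\hilb^n(S)$ lies on exactly one of them, say $C$.
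The map $\xi\mapsto\mO_C(\xi)$ is birational onto the relative Picard variety of degree $n$.
For every odd $m>0$, we therefore have a dominant rational map
\[\mu_{S,m}\colon\hilb^n(S)\rto M_S(0,2L,m),\qquad
\xi\mapsto\mO_C(m\xi)\otimes\omega_C^{\otimes(1-m)/2}\]
of degree $m^{2n}$. Its target is a hyperk\"ahler manifold of $\kthree^{[n]}$ type.

\begin{theorem}\label{Partners}
Let $S'=M_S(r,L,s)$ with $s$ odd, and let $L'$ be the ample generator of $\pic(S')$.
Choose $m>0$ with $m\equiv 0\bmod s$ and $m\equiv 1\bmod 4r$.
Then $M_S(0,2L,s)$ and $M_{S'}(0,2L',m)$ are birational.
Hence $\mu_{S,s}$ and $\mu_{S',m}$ give dominant rational maps
\[\hilb^{2d+1}(S)\rto M_S(0,2L,s)\lto\hilb^{2d+1}(S').\]
\end{theorem}
\begin{proof}
The vector $u=(16r,4L,s)$ is isotropic and orthogonal to $v=(0,2L,s)$.
Since $\gcd(16r,s)=1$, the moduli space $M_S(u)$ is fine, and it is isomorphic to $S'$ by \cite[Prop.~2.1]{MMY}.
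We obtain a Hodge isometry $\Phi\colon\widetilde{\HH}(S,\Z)\to\widetilde{\HH}(S',\Z)$ with $\Phi(u)=(0,0,1)$.
As $(v)^2=4d$ and $(L')^2=d$, we have $\Phi(v)=(0,\pm 2L',\chi)$ for some $\chi\in\Z$.
After composing $\Phi$ with $-\id$ on $\HH^2(S',\Z)$ if necessary, the sign is positive.

Write $\Phi^{-1}(1,0,0)=(\alpha,\beta L,\gamma)$. Pairing this vector with $u$ and with $v$ gives
\[\alpha s+16r\gamma-4\beta d=1\qquad\text{and}\qquad\chi=\alpha s-2\beta d.\]
As $2d=4rs$, it follows that $\chi\equiv 0\bmod s$ and $\chi\equiv 1\bmod 4r$. So $\chi\equiv m\bmod 2d$.
Tensoring with $L'$ changes $\chi$ by $2d$, and we can assume that $\Phi(v)=(0,2L',m)$.
The two moduli spaces are then birational by \cite[Cor.~9.9]{MarSur}.
\end{proof}

\begin{example}
For the two K3 surfaces associated to the same cubic fourfold, $\Stau\cong M_S(3,L,d/6)$ by \cite[Thm.~1]{Bra}.
So when $\rho(S)=1$, the theorem applies with $s=3$ and $r=d/6$.
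Take $d=6\cdot 73$, for which $\hilb^2(S)$ and $\hilb^2(\Stau)$ are not birational \cite[Sec.~4.1]{Bra}.
Here $n=877$ and we can take $m=585$. Thus $M_S(0,2L,3)$ is birational to $M_{\Stau}(0,2L^{\tau},585)$,
and it is dominated by both $\hilb^{877}(S)$ and $\hilb^{877}(\Stau)$.
\end{example}

\end{document}
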